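\documentclass[12pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\cS{\mathcal S}
\def\cE{\mathcal E}
\def\cL{\mathcal L}
\def\cA{\mathcal A}
\def\cU{\mathcal U}
\def\bj{\mathbf j}
\def\fc{\mathfrak c}

\title{Growth of Sobolev norms for the quintic NLS\\ on generic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the defocusing quintic Schr\"odinger equation on a closed surface. For each $s>5$, and for a $C^\infty$-generic metric among those with an elliptic closed geodesic, we construct solutions whose $H^s$ norm goes from arbitrarily small to arbitrarily large. No symmetry and no arithmetic property of the spectrum is assumed. The energy is carried by Gaussian beams along one long closed geodesic, whose dispersion law can be prescribed to high order by a small change of the metric.
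\end{abstract}

\section{Introduction}

Let $M$ be a closed oriented surface with a smooth Riemannian metric $g$. The defocusing quintic NLS on $(M,g)$ is
\begin{equation}\label{nls}
i\partial_tu+\Delta_g u=|u|^4u .
\end{equation}
Smooth data give global smooth solutions \cite{BGT}. The mass and the energy
$$
\int_M|u|^2,\qquad \int_M|\nabla u|^2+\frac13\int_M|u|^6
$$
are conserved, so the origin is Lyapunov stable in $H^1$. The question is whether it is stable for the higher norms $\|u\|_{H^s}=\|(1-\Delta_g)^{s/2}u\|_{L^2}$.

On the square torus it is not. This was proved by Haus and Procesi \cite{HP}, following the work \cite{CKSTT} on the cubic equation. Both proofs use exact resonances among the eigenvalues $|k|^2$, together with conservation of momentum. A small change of the metric destroys both. One may therefore ask whether the instability is a feature of the equation or an accident of the flat torus. We show that it is typical in a large open set of geometries.

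A closed geodesic is \emph{elliptic} if its linearized Poincar\'e map has trace in $(-2,2)$. Let $\cE$ be the set of smooth metrics on $M$ that have an elliptic closed geodesic, with the $C^\infty$ topology. It is a Baire space.

\begin{theorem}\label{main}
Let $s>5$. There is a dense $G_\delta$ subset of $\cE$ all of whose elements $g$ have the following property. For all $\delta,K>0$ there are a global smooth solution $u$ of \eqref{nls} and a time $T>0$ such that
$$
\|u(0)\|_{H^s}<\delta,\qquad \|u(T)\|_{H^s}>K .
$$
\end{theorem}

The set $\cE$ is nonempty and $C^2$-open on every surface. By \cite{CM}, the metrics which lie in $\cE$ or have an Anosov geodesic flow are $C^2$-dense. The sphere and the torus carry no Anosov metric, so on these two surfaces $\cE$ is $C^2$-open and $C^2$-dense in the space of all metrics.

\subsection{Some literature}

On a general surface, Sobolev norms grow at most polynomially in time; see \cite{PTV} and its references. Lower bounds were obtained by Kuksin \cite{Kuk} for large data, and then in \cite{CKSTT} for small data on the square torus. The method of \cite{CKSTT} was made quantitative in \cite{GK}. It was extended to higher powers in \cite{HP,GHP}, and to irrational flat tori in \cite{GG}.

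Bambusi, Guardia and Langella \cite{BGL} recently treated the cubic equation on the square torus with any smooth potential. For $s>1$ they obtain growth by an arbitrary factor, though not from small to large. Bourgain's question \cite{Bou} on unbounded orbits was answered on $\R\times\T^2$ in \cite{HPTV}. For the cubic equation on the square torus it was answered by Chen \cite{Chen1}, who has also announced smooth solutions with the sharp growth exponent \cite{Chen2}. Chen uses the integrability of the cubic equation on the circle. In all these constructions the metric is flat. We know of no earlier result of the type of Theorem \ref{main} for metrics without symmetry.

Several of our tools have a history. Gaussian beams along elliptic geodesics go back to \cite{BL,Ral}, and their normal form is developed in \cite{Zel}. They were used for the NLS in \cite{Tho,ACMT}, to study instability of the flow at low regularity and to build nonlinear quasimodes. Bounded exchanges of energy through one-dimensional six-wave resonances were found in \cite{GT,HT}. Our toy model imitates the spin chain with perfect state transfer of \cite{CDEL}. The idea of creating very degenerate periodic orbits near an elliptic point, in order to prescribe the dynamics by small perturbations, comes from \cite{GelTur}.

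\subsection{Informal description of the results}

An elliptic closed geodesic of length $2\pi$, with irrational rotation number $\omega$, carries a sequence of quasimodes. The $m$-th one oscillates like $e^{im\tau}$ along the geodesic and is a Gaussian of width $m^{-1/2}$ across it. Its frequency has an expansion
\begin{equation}\label{disp}
\lambda(m)\sim m^2+\omega m+\fc_0+\frac{\fc_1}{m}+\frac{\fc_2}{m^2}+\dots
\end{equation}
These beams interact much like Fourier modes on a circle, where the quintic equation has nontrivial resonances. There are two difficulties.

The first is to move energy with one-dimensional resonances. As observed in \cite[Appendix C]{HP}, a single one does not transfer all the mass. We therefore transfer only a small amount. A weak \emph{signal} climbs a ladder of $n$ frequencies. At each rung it draws energy from four stronger \emph{pumps}, which barely change. The signal then obeys an almost linear equation, and we choose the pumps so that this equation carries it from the bottom of the ladder to the top.

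The second difficulty is the time scale. Beams with frequency of order $N$ and $H^s$ norm of order one interact in time $N^{4s-1}$. Over such a time, about $4s$ of the coefficients $\fc_j$ spoil the resonances. On a given geodesic they cannot in general be removed by a small perturbation. So we first create, near the given geodesic, a band of very long closed geodesics. A further perturbation of size $\alpha^2$ makes one of them weakly elliptic. Its coefficients $\fc_j$ are of size $\alpha^{-j}$, and perturbations of size $\alpha^2$ change them by the same amount. Hence they can all be cancelled, however small $\alpha$ is.

The rest of the spectrum of $\Delta_g$ is never used. The interaction time is comparable to $\|u\|_{L^\infty}^{-4}$, and on that time Gronwall's lemma controls the error.

\subsection{Comparison with the flat case}

The theorem of \cite{HP} holds for all $s>1$, whereas ours requires $s>5$. The restriction comes only from the weakness of the signal in Proposition \ref{slider}. Like \cite{CKSTT,HP}, we obtain arbitrarily large finite growth, with no bound on $T$. We do not obtain an unbounded orbit. Finally, genericity in Theorem \ref{main} refers to the metric. We do not address whether growth is typical among initial data.

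\subsection{Plan of the paper}

Section \ref{sec.toy} introduces the toy model and finds an orbit that climbs the ladder. Section \ref{sec.set} chooses the frequencies, and Section \ref{sec.metric} chooses the metric. Section \ref{sec.proof} passes to the NLS and proves Theorem \ref{main}. The construction of the band and the solution of the homological equation are in the two appendices.

\section{The toy model}\label{sec.toy}

Fix $n\ge1$. The index set $\cS$ consists of the \emph{signal} indices $0,\dots,n$ and of $4n$ distinct \emph{pump} indices $a_i,b_i,c_i,d_i$, $1\le i\le n$. Let $(e_j)$ be the standard basis of $\Z^\cS$ and put
$$
\nu_i=e_{i-1}+e_{a_i}+e_{b_i}-e_i-e_{c_i}-e_{d_i}.
$$
Functions of a vector $\xi\in\R^\cS$, such as $\xi^2$, are taken componentwise. For $\ell\in\Z^\cS$ we write $|\ell|=\sum|\ell_j|$.

\begin{definition}[Ladder]
A ladder is a vector $\xi\in(0,\infty)^\cS$ such that $\nu_i\cdot\xi=\nu_i\cdot\xi^2=0$ for all $i$.
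\end{definition}

\begin{definition}[Resonance]
A sextuple $\bj\in\cS^6$ is resonant if
$$
\nu(\bj):=e_{j_1}+e_{j_2}+e_{j_3}-e_{j_4}-e_{j_5}-e_{j_6}\in\{0,\pm\nu_1,\dots,\pm\nu_n\}.
$$
\end{definition}

Let $\eta\in\R^n$ be a vector of \emph{detunings}. Set $\eta(\bj)=0$ if $\nu(\bj)=0$, and $\eta(\bj)=\pm\eta_i$ if $\nu(\bj)=\pm\nu_i$. The toy model with parameters $(\xi,\eta)$ is
\begin{equation}\label{toy}
i\dot\beta_j=\sum_{\substack{\bj\ \mathrm{resonant}\\ j_6=j}}G_\bj\,e^{-i\eta(\bj)t}\,\beta_{j_1}\beta_{j_2}\beta_{j_3}\bar\beta_{j_4}\bar\beta_{j_5},
\qquad
G_\bj=\frac{(\xi_{j_1}\cdots\xi_{j_6})^{1/4}}{(\xi_{j_1}+\dots+\xi_{j_6})^{1/2}} .
\end{equation}
The coefficient $G_\bj$ will arise as the overlap of six Gaussians. We measure $\beta$ by $|\beta|_s^2=\sum_j\xi_j^{2s}|\beta_j|^2$.

\subsection{Constants of motion}

Write $I_j=|\beta_j|^2$, and let $G_i$ be the value of $G_\bj$ when $\nu(\bj)=\pm\nu_i$. Then \eqref{toy} reads $i\dot\beta_j=\partial\mathcal H/\partial\bar\beta_j$, with
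$$
\mathcal H=\mathcal H_0(I)+\sum_{i=1}^n12\,G_i\left(e^{-i\eta_it}\beta_{i-1}\beta_{a_i}\beta_{b_i}\bar\beta_i\bar\beta_{c_i}\bar\beta_{d_i}+\mathrm{c.c.}\right).
$$
Here $\mathcal H_0$ is a cubic form. The coefficient of $I_jI_kI_l$ is at most a constant times the geometric mean of the two smallest numbers among $\xi_j,\xi_k,\xi_l$.

The vector $\dot I$ lies in the span of the $\nu_i$. Hence the total mass is constant, and solutions are global. The signal mass $\mu=\sum_{i=0}^nI_i$ is constant too. If initially all of it is at the index $0$, then
\begin{equation}\label{actions}
I(t)=I(0)-\sum_{i=1}^n\Big(\sum_{l=i}^nI_l(t)\Big)\nu_i .
\end{equation}
In particular each pump action moves by at most $\mu$.

\subsection{Existence of a climbing solution}

\begin{proposition}\label{slider}
Let $k_*\ge1$. Let $\xi$ be a ladder with $\xi_i=\sqrt{k_*^2+i}$ for $0\le i\le n$, and with all pump frequencies in $[\frac12,5]$. Put $T_0=\pi n/2$. There are $\eta\in\R^n$ and a nonzero solution of \eqref{toy} such that
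$$
|\beta(T_0)|_s^2\ge c\,n^{s-5}\,|\beta(0)|_s^2 ,
$$
where $c>0$ depends only on $s$ and $k_*$.
\end{proposition}

\begin{proof}
Implicit constants do not depend on $n$. Note that $G_i\asymp1$. Define $\rho_i>0$ by
$$
12\,G_i\rho_i^4=\frac1n\sqrt{i(n+1-i)} ,
$$
so that $\rho_i\lesssim1$. At time zero give the four pumps of rung $i$ the value $\rho_i$. Put $\beta_0(0)=\sqrt\mu$ with $0<\mu\le1$, and $\beta_i(0)=0$ for $1\le i\le n$.

Let $I^0$ be the vector of initial pump actions, with zero signal actions. Put $\Omega=\nabla\mathcal H_0$ and $\Omega^0=\Omega(I^0)$, and choose
$$
\eta_i=-\nu_i\cdot\Omega^0 .
$$
In the variables $z_j=e^{i\Omega^0_jt}\beta_j$ the oscillating factors disappear, and $\Omega(I)$ is replaced by $\Omega(I)-\Omega^0$.

Now $\Omega_j(I)-\Omega_j^0$ is a linear combination of the differences $I_kI_l-I_k^0I_l^0$. When $k$ and $l$ are both pumps, the coefficient is $O(1)$, and by \eqref{actions} these terms add up to $O(n^2\mu)$. The other coefficients are $O(n^{1/2})$, and those terms add up to $O(n^{3/2}\mu)$. Thus
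$$
|\Omega_j(I(t))-\Omega_j^0|\lesssim n^2\mu\qquad\text{for all }j,t.
$$
A pump $j$ of rung $i$ has $|z_j|\lesssim1$, and its equation gives $|\dot z_j|\lesssim n^2\mu$. Hence $|z_j-\rho_i|\lesssim n^3\mu$ on $[0,T_0]$.

The signal $z=(z_0,\dots,z_n)$ therefore solves $i\dot z=(\mathsf J+\mathsf E(t))z$. The matrix $\mathsf E$ is tridiagonal with entries $O(n^3\mu)$. The matrix $\mathsf J$ is symmetric and tridiagonal, with zero diagonal and $\mathsf J_{i-1,i}=\frac1n\sqrt{i(n+1-i)}$. Since $|z|=\sqrt\mu$, Duhamel's formula gives
$$
|z(T_0)-e^{-iT_0\mathsf J}z(0)|\lesssim n^4\mu^{3/2}.
$$
In the basis $\binom ni^{1/2}X^{n-i}Y^i$ of homogeneous polynomials, $n\mathsf J$ is the matrix of $X\partial_Y+Y\partial_X$. So $e^{-iT_0\mathsf J}$ sends $X^n$ to $(-iY)^n$. If $\mu$ is a small enough constant times $n^{-4}$, we get $|\beta_n(T_0)|^2\ge\mu/4$. Then $|\beta(T_0)|_s^2\gtrsim n^{s-4}$, while $|\beta(0)|_s^2\lesssim n$.
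\end{proof}

\section{Construction of the frequency set}\label{sec.set}

The frequencies must be rational and must have no unwanted resonances. They must also produce the $n$ detunings. The number of coefficients in \eqref{disp} that we can use is bounded independently of $n$. So we shall obtain all the detunings from the single function
$$
\Psi(x)=x^{-1}-x^{-2}.
$$

\subsection{Genericity of non-degenerate ladders}

We parametrize ladders by the signal frequencies $\xi_0,\dots,\xi_n$ and by two numbers $u_i\ne0$, $v_i$ for each rung. With $h_i=\xi_i-\xi_{i-1}$ and $E_i=\xi_i^2-\xi_{i-1}^2$, set
\begin{equation}\label{param}
\begin{aligned}
\xi_{b_i}&=v_i-\tfrac12(u_i-h_i),&\qquad \xi_{d_i}&=v_i+\tfrac12(u_i-h_i),\\
\xi_{c_i}&=\frac{E_i+2v_i(u_i-h_i)}{2u_i}-\frac{u_i}2,&\xi_{a_i}&=\xi_{c_i}+u_i .
\end{aligned}
\end{equation}
Then $\nu_i\cdot\xi=\nu_i\cdot\xi^2=0$, and rational parameters give a rational $\xi$.

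\begin{definition}[Non-degeneracy]
A ladder is non-degenerate if its entries are distinct and the following holds. Whenever $\ell\in\Z^\cS$ satisfies $\sum\ell_j=1$, $|\ell|\le5$ and
$$
P_\ell:=\ell\cdot\xi^2-(\ell\cdot\xi)^2=0,
$$
there is $j\in\cS$ with $\ell-e_j\in\{0,\pm\nu_1,\dots,\pm\nu_n\}$.
\end{definition}

The index $j$ is unique, because $\xi_j=\ell\cdot\xi$.

\begin{lemma}\label{generic}
The parameters that give degenerate ladders lie in a proper algebraic subset.
\end{lemma}

\begin{proof}
We regard the $\xi_j$ as rational functions of the parameters. For $\ell\in\R^\cS$, let $X_i$ be the part of $\ell\cdot\xi$ coming from the pumps of rung $i$. It is the only part that can depend on $(u_i,v_i)$. The functions $1,u_i,\xi_{b_i},\xi_{c_i}$ of $(u_i,v_i)$ are linearly independent when $h_i\ne0$. So $X_i$ is independent of $(u_i,v_i)$ only if $\ell$ is proportional to $\nu_i$ on these four pumps. It follows that $\ell\cdot\xi\equiv0$ only if $\ell$ lies in $V=\operatorname{span}(\nu_i)$. In particular the functions $\xi_j$ are distinct.

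Suppose that $\sum\ell_j=1$ and $P_\ell\equiv0$. We claim that $\ell\in e_j+V$ for some $j$. Adding an element of $V$ to $\ell$ changes neither hypothesis. Differentiate $P_\ell$ once in a parameter of rung $i$ and once in a parameter of another rung. This shows that at most one $X_i$ depends on its parameters $(u_i,v_i)$. Modulo $V$, we may thus assume that $\ell$ vanishes on all pumps outside one rung $i$.

Suppose first that $\ell_j\neq0$ for a signal index $j\ne i-1,i$. Write $\ell=\ell_je_j+\ell'$. Then $\ell'\cdot\xi$ and $\ell'\cdot\xi^2$ do not depend on $\xi_j$. The coefficients of $\xi_j^2$ and $\xi_j$ in $P_\ell$ give $\ell_j=1$ and $\ell'\cdot\xi\equiv0$, as claimed.

Otherwise $\ell$ is supported on the six indices of $\nu_i$. Their frequencies fill an open piece of the quadric $\nu_i\cdot\xi^2=0$ in the hyperplane $\nu_i\cdot\xi=0$ of $\R^6$. This quadric has rank four, so it is irreducible. Hence $P_\ell=c\,\nu_i\cdot\xi^2$ on the hyperplane, for some constant $c$. With $\ell'=\ell-c\nu_i$, we get
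\begin{equation}\label{square}
\ell'\cdot\xi^2=(\ell'\cdot\xi)^2
\end{equation}
on the hyperplane. Restriction to a hyperplane lowers the rank of a quadratic form by at most two. So $\ell'$ has at most three nonzero entries. The corresponding coordinates are free on the hyperplane, and \eqref{square} forces $\ell'=e_j$. The claim follows.

If moreover $\ell$ is integral and $|\ell|\le5$, then $|\ell-e_j|\le6$. The $\nu_i$ involve disjoint sets of four pumps, so $\ell-e_j$ is $0$ or $\pm\nu_i$. Degeneracy therefore requires the vanishing of one of finitely many nonzero rational functions.
\end{proof}

\subsection{The density argument and the detunings}

\begin{proposition}\label{set}
Let $s>5$ and $L>0$. There are $n$, a rational non-degenerate ladder $\xi$ and a number $D>0$ with the following property. The toy model with detunings
\begin{equation}\label{eta}
\eta_i=D\,\nu_i\cdot\Psi(\xi)
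\end{equation}
has a solution with $|\beta(T_0)|_s>L|\beta(0)|_s$.
\end{proposition}

\begin{proof}
In \eqref{param} take $\xi_i=\sqrt{k_*^2+i}$, $u_i=1$ and $v_i\in[1,4]$. Then $E_i=1$ and $0<h_i\le1/(2k_*)$, and the pump frequencies lie in $[\frac12,5]$. Let $f_i(v_i)=\nu_i\cdot\Psi(\xi)$. As $k_*\to\infty$,
$$
f_i(v)\longrightarrow\Psi(v+1)+\Psi(v-\tfrac12)-\Psi(v)-\Psi(v+\tfrac12),
$$
uniformly in $i$ and $v$. Since $\Psi''(x)=2(x-3)x^{-4}$, the limit is negative at $v=1$ and positive at $v=4$. Fix $k_*$, independent of $n$, so that every $f_i$ has these signs. Each $f_i$ is a rational function, so it has an isolated zero $v_i^0\in(1,4)$ at which it changes sign. Let $\xi^0$ be the corresponding ladder.

For large $n$, Proposition \ref{slider} gives detunings $\eta^0$ and a solution with the required growth. The strict inequality persists for all $(\xi,\eta)$ near $(\xi^0,\eta^0)$. By the intermediate value theorem, for large $D$ the equations $Df_i(v_i)=\eta_i^0$ have solutions $v_i$ as close to $v_i^0$ as we wish. Fix such a $D$. By Lemma \ref{generic}, we can then move all the parameters slightly to rational values that give a non-degenerate ladder.
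\end{proof}

\section{Construction of the metric}\label{sec.metric}

\subsection{Gaussian beams}

Let $\gamma$ be a prime closed geodesic. Whenever we discuss beams along $\gamma$, we multiply the metric by a constant so that $\gamma$ has length $2\pi$. We write $\T=\R/2\pi\Z$ and $D_x=-i\partial_x$.

By \emph{adapted coordinates} we mean an immersion $\iota$ of a thin cylinder $\T\times(-y_0,y_0)$ into $M$, with $\iota(\tau,0)=\gamma(\tau)$, in which the principal symbol of $-\Delta$ is
$$
H(\tau,y,\sigma,p)=\big(1+\kappa(\tau)y^2+O(y^3)\big)\sigma^2+\big(1+O(y^2)\big)p^2 .
$$
Fermi coordinates are adapted. They remain so if the metric is multiplied by a function of the form $1+O(y^2)$. With $y=z/\sqrt m$, Taylor expansion gives
\begin{equation}\label{expansion}
e^{-im\tau}(-\Delta)e^{im\tau}\sim m^2+m\Big(\cL+\sum_{j\ge1}m^{-j/2}\cL_j\Big),\qquad \cL=2D_\tau+D_z^2+\kappa(\tau)z^2 .
\end{equation}
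Each $\cL_j$ is a differential operator with coefficients polynomial in $z$, and has parity $(-1)^j$ in $z$.

Suppose that $\gamma$ is elliptic. Then $Q''+\kappa Q=0$ has a complex Floquet solution with $\operatorname{Im}(\bar QQ')=1$ and $|Q|$ periodic. Let $\omega$ be the mean of $|Q|^{-2}$; the Floquet multipliers are $e^{\pm2\pi i\omega}$. Let $\psi$ be a primitive of $|Q|^{-2}-\omega$, and define
$$
(Uf)(\tau,z)=|Q|^{-1/2}\exp\Big(\frac{i|Q|'z^2}{2|Q|}\Big)\Big[e^{-i\psi(\tau)(D_z^2+z^2)/2}f(\tau,\cdot)\Big]\Big(\frac z{|Q|}\Big).
$$
This operator is unitary and periodic in $\tau$. A direct computation gives
\begin{equation}\label{osc}
U^{-1}\cL U=2D_\tau+\omega(D_z^2+z^2).
\end{equation}
The eigenvalues are $2k+\omega(2l+1)$, with $k\in\Z$ and $l\ge0$. If $\omega$ is irrational, the eigenvalue $\omega$ is simple, with eigenfunction $\phi_0=U(\pi^{-1/4}e^{-z^2/2})$.

Formal perturbation theory then gives an eigenfunction
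\begin{equation}\label{formal}
\phi\sim\phi_0+\sum_{j\ge1}m^{-j/2}\phi_j
\end{equation}
of \eqref{expansion}, where $\phi_j/\phi_0$ is a polynomial in $z$ with smooth periodic coefficients. The formal eigenvalue is unique. By parity it has the form \eqref{disp}. This defines the numbers $\fc_j$.

We say that $\omega$ is \emph{Diophantine} if $\operatorname{dist}(l\omega,\Z)\ge c\,l^{-C}$ for all $l\ge1$. We say that $\gamma$ has \emph{generic crossings} if all its self-intersections are double points and the cosine of each crossing angle is irrational.

\subsection{Prescribing the dispersion law}

The first step is geometric. It is proved in Appendix \ref{app.band}.

\begin{proposition}\label{band}
Every $g\in\cE$ is a $C^\infty$ limit of metrics having a prime closed geodesic $\gamma$ with the following properties. It has generic crossings. Its Poincar\'e map has a smooth curve of fixed points through the point $\gamma$. The differential of that map at $\gamma$ is not the identity.
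\end{proposition}

\begin{proposition}\label{metric}
Let $g\in\cE$ and let $A\ge3$ be an integer. There is a smooth family of metrics $g_\theta$, defined for small $\theta\in\R^2$, with $g_0$ arbitrarily $C^\infty$-close to $g$, such that:
\begin{enumerate}
\item the $g_\theta$ share a prime elliptic closed geodesic $\gamma$ with generic crossings, with the same adapted coordinates, the same crossing angles and the same $\kappa$;
\item $\omega$ is Diophantine;
\item $\fc_1=\theta_1$, $\fc_2=\theta_2$ and $\fc_3=\dots=\fc_A=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $(g,\gamma)$ is as in Proposition \ref{band}. Use Fermi coordinates and put $\hbar=1/m$. We work with formal Weyl symbols, that is, power series in $y,p,\sigma,\hbar$ with smooth periodic coefficients in $\tau$. Acting on half-densities, $\hbar^2e^{-im\tau}(-\Delta)e^{im\tau}$ has symbol $H(\tau,y,1+\sigma,p)+O(\hbar^2)$.

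\emph{Step 1: straightening the band.} The closed orbits through the curve of fixed points form an invariant Lagrangian annulus $\Gamma\subset\{H=1\}$. They all have the same period. Let $J$ be the corresponding nonzero periodic Jacobi field. We make three symplectic changes of variables.

First, we make a periodic linear symplectic change of $(y,p)$ whose matrix has first column $(J,J')$. It is accompanied by the addition of a quadratic form in $(y,p)$ to $\sigma$. After this, $\Gamma$ is the graph of $dS$ for a periodic function $S(\tau,y)=O(y^3)$. Second, we subtract $dS$ from $(\sigma,p)$, so that $\Gamma=\{\sigma=p=0\}$. The flow on $\Gamma$ is periodic with constant period. So, third, we lift a diffeomorphism $\mathrm{id}+O(y^2)$ of the cylinder which turns its generator into $2\partial_\tau$.

In the new variables,
\begin{equation}\label{flat}
H=1+2\sigma+H_2,\qquad H_2\ \text{vanishes to second order at }\sigma=p=0 .
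\end{equation}
Let $a(\tau)$ be the coefficient of $p^2$ in $H_2$ at $y=0$, and let $\bar a$ be its mean. The linearized Poincar\'e map is $(y,p)\mapsto(y+2\pi\bar ap,p)$. Hence $\bar a\ne0$.

The three changes are quantized by a $\tau$-dependent metaplectic operator, by multiplication by $e^{iS/\hbar}$, and by pullback of half-densities. The first of these is periodic up to a sign. Each of them conjugates the coordinate operators to the Weyl quantizations of the transformed coordinates. Symmetrized Moyal products agree with ordinary products up to $O(\hbar^2)$. So every Weyl symbol transforms classically up to $O(\hbar^2)$.

\emph{Step 2: the perturbation.} Let $\chi(\tau)\ge0$ be a nonzero bump function supported on a short arc without crossings. Let $\epsilon=\operatorname{sign}\bar a$, and put
$$
W=\chi(\tau)\Big(\epsilon y^2+\sum_{j=2}^{A+1}w_jy^{2j+2}\Big)
$$
in the original Fermi coordinates. After multiplication by a fixed cutoff in $y$, this is a function on $M$. For small $\alpha>0$ consider the metric $(1+\alpha^2W)^{-1}g$. The curve $\gamma$ is still a geodesic, with the same length and the same crossing angles. The symbol becomes $H+\alpha^2WH+O(\hbar^2)$.

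In the variables of Step 1 we rescale by
$$
\hbar=\alpha h,\qquad y=\sqrt h\,z,\qquad\text{so that}\qquad p=\alpha\sqrt h\,D_z,\qquad\sigma=\alpha hD_\tau .
$$
Subtract $1$ from the operator and divide by $\alpha h$. The term $2\sigma$ gives $2D_\tau$. By \eqref{flat}, every monomial of $H_2$ contains a factor $\alpha^2h$. The same is true of $\alpha^2WH$ and of the terms $O(\hbar^2)$. We obtain the operator
\begin{equation}\label{scaled}
2D_\tau+\alpha\sum_{j\ge0}h^{j/2}B_j .
\end{equation}
The $B_j$ are differential operators with coefficients polynomial in $z$. These coefficients stay bounded in $C^\infty(\T)$ as $\alpha\to0$, provided the $w_j$ stay bounded. The operator
$$
B_0=a(\tau)D_z^2+\epsilon\chi J^2z^2+O(\alpha)
$$
is the Weyl quantization of a real quadratic form and does not involve the $w_j$. The coefficient $w_j$ first occurs in $B_{2j}$, through the term
\begin{equation}\label{first}
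w_j\,\chi(\tau)\big(J(\tau)z+O(\alpha)D_z\big)^{2j+2}.
\end{equation}

\emph{Step 3: uniform perturbation theory.} The $\tau$-average of the quadratic form $B_0$ is definite at $\alpha=0$. So the classical monodromy of $2D_\tau+\alpha B_0$ is $\exp(2\pi\alpha X_\alpha)$, where $X_\alpha$ tends to an infinitesimally elliptic matrix. By Floquet's theorem, a periodic linear symplectic change, which converges as $\alpha\to0$, turns this operator into
$$
2D_\tau+\omega_\alpha(D_z^2+z^2),\qquad\text{where }\omega_\alpha/\alpha\text{ has a nonzero limit}.
$$
The form \eqref{scaled} and the bounds are preserved. In particular $\gamma$ is now elliptic, and $\omega\equiv\pm\omega_\alpha$ modulo $1$. From now on we let $\alpha\to0$ along values for which $\omega_\alpha$ is Diophantine.

Expand in Hermite functions, and subtract the eigenvalue $\omega_\alpha$ of the Gaussian. On the $l$-th component the leading operator is $2D_\tau+2l\omega_\alpha$. For fixed $l$ its inverse is $O(1/\alpha)$ on each $C^k(\T)$; when $l=0$ we restrict to functions of mean zero. Every perturbing term in \eqref{scaled} carries a factor $\alpha$. By induction, each coefficient of the formal eigenfunction is bounded as $\alpha\to0$. The formal eigenvalue of \eqref{scaled} is therefore
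$$
\omega_\alpha+\alpha\sum_{j\ge1}\mathfrak e_jh^j,\qquad\text{with each }\mathfrak e_j\text{ bounded}.
$$
Odd powers of $\sqrt h$ are absent by parity. By \eqref{first},
\begin{equation}\label{triangular}
\mathfrak e_j=q_j(\alpha)\,w_j+F_j(\alpha;w_2,\dots,w_{j-1}),\qquad 2\le j\le A+1 .
\end{equation}
Here $F_j$ is a polynomial in the $w$'s with bounded coefficients. As $\alpha\to0$, $q_j(\alpha)$ tends to a positive multiple of $\int\chi J^{2j+2}$. This integral is positive because the zeros of $J$ are isolated. We can thus solve $\mathfrak e_2=\dots=\mathfrak e_{A+1}=0$ successively, with $w_j$ bounded as $\alpha\to0$. The resulting metrics converge to $g$ in $C^\infty$. Fix a small $\alpha$ and call the metric $g_0$.

\emph{Step 4: return to \eqref{disp}.} Undo all the conjugations. We get a periodic or antiperiodic formal eigenfunction of \eqref{expansion} whose leading term is a Gaussian. By \eqref{osc}, that term is a multiple of $e^{ik\tau}\phi_0$ for some $k\in\frac12\Z$. The factor $e^{ik\tau}$ shifts $m$ to $m+k$. Uniqueness of the formal eigenvalue gives
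$$
\lambda(m+k)\sim m^2+\omega_\alpha m+\sum_{j\ge1}\mathfrak e_j\,(\alpha m)^{1-j}.
$$
So $(\fc_1,\dots,\fc_A)$ is an invertible linear function of $(\mathfrak e_2,\dots,\mathfrak e_{A+1})$. It vanishes for $g_0$. By \eqref{triangular} we can make it equal to $(\theta_1,\theta_2,0,\dots,0)$, with $w_j$ depending polynomially on $\theta$. Changing the $w_j$ does not change $\kappa$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec.proof}

Let $\cU(\delta,K)$ be the set of metrics for which \eqref{nls} has a smooth solution with $\|u(0)\|_{H^s}<\delta$ and $\|u(T)\|_{H^s}>K$ for some $T>0$.

This set is open. Indeed, let $g'\to g$ in $C^\infty$. The $H^s$ norms of $g'$ and $g$ are equivalent with constants tending to one, by elliptic regularity and interpolation. A smooth solution for $g$ solves the equation for $g'$ up to an error that tends to zero in $C([0,T];H^s)$. Since $H^s$ is an algebra, Gronwall's lemma shows that the solutions with the same datum converge on $[0,T]$.

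By Baire's theorem, it remains to prove that the closure of each $\cU(\delta,K)$ contains $\cE$. Take $A\ge8s$ in Proposition \ref{metric}. We shall show that $g_0$ lies in the closure of $\cU(\delta,K)$ for all $\delta,K$. By the scaling of \eqref{nls}, this statement is unchanged if the metrics are multiplied by a constant. So we may assume that $\gamma$ has length $2\pi$.

Apply Proposition \ref{set} with $L=4K/\delta$. Its data $n,\xi,D,\beta,T_0$ are now fixed, and constants may depend on them. Let $N\to\infty$ along integers for which all $m_j=N\xi_j$ are integers. Put
$$
\varepsilon=\frac{\delta N^{-s}}{2|\beta(0)|_s},\qquad r=C_\gamma\,\varepsilon^4N,\qquad\theta=(rDN,-rDN^2),
$$
where $C_\gamma>0$ is defined in \eqref{overlap} below. Then $\theta\to0$. We work with the metric $g_\theta$ and show that $g_\theta\in\cU(\delta,K)$ for large $N$. These metrics converge in $C^\infty$ and share the operator $\cL$, so all estimates below are uniform.

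Fix an even integer $k\ge s$, and set
$$
\|f\|_*=\|(1-N^{-2}\Delta)^{k/2}f\|_{L^2},\qquad\|f\|_{*,\infty}=\sum_{l\le k}N^{-l}\|\nabla^lf\|_{L^\infty}.
$$
Then $\|f\|_{H^s}\le N^s\|f\|_*$. In charts dilated by $N$, the usual product estimates read $\|ff'\|_*\lesssim\|f\|_{*,\infty}\|f'\|_*$ and $\|ff'\|_*\lesssim N\|f\|_*\|f'\|_*$. Also $\|f\|_{*,\infty}$ is at most $CN$ times the norm $\|f\|_*$ taken with $k+2$ in place of $k$. The product estimates give
\begin{equation}\label{lip}
\big\||f+e|^4(f+e)-|f|^4f\big\|_*\lesssim\big(\|f\|_{*,\infty}+N\|e\|_*\big)^4\|e\|_* .
\end{equation}

\subsection{The quasimodes and their products}

Let $\vartheta(y)$ be a fixed cutoff equal to one near $0$. Let $\iota_*$ denote summation over the preimages of a point. Truncate the series \eqref{formal} with $m=m_j$ at a high order, call the result $\phi^{(j)}$, and put
$$
\varphi_j=\iota_*\Big((2\pi)^{-1/2}m_j^{1/4}\,\vartheta(y)\,e^{im_j\tau}\phi^{(j)}(\tau,\sqrt{m_j}\,y)\Big).
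$$
Our choice of $\theta$ gives $\theta_1/m_j+\theta_2/m_j^2=rD\Psi(\xi_j)$. So we set
$$
\lambda_j=m_j^2+\omega m_j+\fc_0+rD\Psi(\xi_j).
$$
Since $\iota_*$ commutes with the Laplacian,
\begin{equation}\label{quasi}
\|(\Delta+\lambda_j)\varphi_j\|_*\lesssim N^{-A},\qquad\|\varphi_j\|_{L^2}=1+o(1),\qquad\|\varphi_j\|_{*,\infty}\lesssim N^{1/4}.
\end{equation}
The $\xi_j$ are distinct. By the spectral theorem, for bounded $\beta$,
\begin{equation}\label{norm}
\Big\|\sum_j\beta_j\varphi_j\Big\|_{H^s}=N^s\big(|\beta|_s+o(1)\big).
\end{equation}

Let $\bj$ be a resonant sextuple. By \eqref{eta},
\begin{equation}\label{mismatch}
\lambda_{j_1}+\lambda_{j_2}+\lambda_{j_3}-\lambda_{j_4}-\lambda_{j_5}-\lambda_{j_6}=r\,\eta(\bj).
\end{equation}
In the product of the six leading terms all phases cancel, because $\nu(\bj)\cdot\xi=0$. Moreover $|\phi_0|=\pi^{-1/4}|Q|^{-1/2}e^{-z^2/2|Q|^2}$. Products that mix two branches at a crossing have integral $O(N^{1/2})$. A Gaussian integration therefore gives
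\begin{equation}\label{overlap}
\int_M\varphi_{j_1}\varphi_{j_2}\varphi_{j_3}\bar\varphi_{j_4}\bar\varphi_{j_5}\bar\varphi_{j_6}=N\big(C_\gamma G_\bj+o(1)\big),
\end{equation}
where $C_\gamma$ is a positive absolute constant times $\int_\T|Q|^{-2}$.

For a quintuple $\mathbf i=(j_1,\dots,j_5)$ put
$$
F_{\mathbf i}=\varphi_{j_1}\varphi_{j_2}\varphi_{j_3}\bar\varphi_{j_4}\bar\varphi_{j_5},\qquad
\Lambda_{\mathbf i}=\lambda_{j_1}+\lambda_{j_2}+\lambda_{j_3}-\lambda_{j_4}-\lambda_{j_5},
$$
and $\beta^{\mathbf i}=\beta_{j_1}\beta_{j_2}\beta_{j_3}\bar\beta_{j_4}\bar\beta_{j_5}$. There is at most one $j$ for which $(\mathbf i,j)$ is resonant. The next lemma is proved in Appendix \ref{app.hom}.

\begin{lemma}\label{hom}
For each $\mathbf i\in\cS^5$ there is a smooth function $w_{\mathbf i}$, with $\|w_{\mathbf i}\|_*\lesssim1$ and $\|w_{\mathbf i}\|_{*,\infty}\lesssim N$, such that
$$
\big\|(-\Delta-\Lambda_{\mathbf i})w_{\mathbf i}-F_{\mathbf i}+Z_{\mathbf i}\big\|_*\lesssim N^{-A}.
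$$
If $\bj=(\mathbf i,j)$ is resonant for some $j$, then $Z_{\mathbf i}=NC_\gamma G^N_\bj\varphi_j$, where $G_\bj^N\to G_\bj$. Otherwise $Z_{\mathbf i}=0$.
\end{lemma}

\subsection{The approximation argument}

Let $\beta^N$ solve \eqref{toy} with $G_\bj^N$ in place of $G_\bj$, and with $\beta^N(0)=\beta(0)$. For large $N$ it exists on $[0,T_0]$, and it converges uniformly to $\beta$. For $0\le t\le T:=T_0/r$, define
$$
u_1=\varepsilon\sum_j\beta_j^N(rt)e^{-i\lambda_jt}\varphi_j,\qquad
u_2=-\varepsilon^5\sum_{\mathbf i}(\beta^N)^{\mathbf i}(rt)\,e^{-i\Lambda_{\mathbf i}t}w_{\mathbf i},
$$
and $u_{\rm a}=u_1+u_2$. Then $\|u_2\|_*\lesssim\varepsilon^5$, and both $u_1$ and $u_{\rm a}$ are $O(\varepsilon N^{1/4})$ in the norm $\|\cdot\|_{*,\infty}$.

We use \eqref{quasi}, \eqref{mismatch}, the equation for $\beta^N$, Lemma \ref{hom} and $A\ge8s$. Up to errors $O(r\varepsilon^5)$ in $\|\cdot\|_*$, they give
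\begin{align*}
(i\partial_t+\Delta)u_1&=\varepsilon^5\sum_{\mathbf i}(\beta^N)^{\mathbf i}e^{-i\Lambda_{\mathbf i}t}Z_{\mathbf i},\\
(i\partial_t+\Delta)u_2&=\varepsilon^5\sum_{\mathbf i}(\beta^N)^{\mathbf i}e^{-i\Lambda_{\mathbf i}t}(F_{\mathbf i}-Z_{\mathbf i}).
\end{align*}
The right sides add up to $|u_1|^4u_1$. By \eqref{lip}, this differs from $|u_{\rm a}|^4u_{\rm a}$ by $O(r\varepsilon^5)$. So $u_{\rm a}$ solves \eqref{nls} up to $O(r\varepsilon^5)$.

Let $u$ be the solution of \eqref{nls} with $u(0)=u_{\rm a}(0)$, and let $e=u-u_{\rm a}$. The group $e^{it\Delta}$ preserves $\|\cdot\|_*$. As long as $N\|e\|_*\le\varepsilon N^{1/4}$, Duhamel's formula and \eqref{lip} give
$$
\|e(t)\|_*\lesssim r\int_0^t\big(\|e(t')\|_*+\varepsilon^5\big)\,dt' .
$$
Since $rT=T_0$ is fixed, Gronwall's lemma gives $\|e\|_*\lesssim\varepsilon^5$. We have $N\varepsilon^5\ll\varepsilon N^{1/4}$, so by continuity this bound holds on all of $[0,T]$. Hence
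$$
\sup_{[0,T]}\|u-u_1\|_{H^s}\lesssim N^s\varepsilon^5\longrightarrow0 .
$$
By \eqref{norm},
$$
\|u(0)\|_{H^s}\to\frac\delta2,\qquad\|u(T)\|_{H^s}\to\frac\delta2\,\frac{|\beta(T_0)|_s}{|\beta(0)|_s}>2K .
$$
Thus $g_\theta\in\cU(\delta,K)$ for large $N$. Theorem \ref{main} follows, with the set $\cE\cap\bigcap_{l\ge1}\cU(1/l,l)$. \qed

\appendix

\section{Proof of Proposition \ref{band}}\label{app.band}

It is enough to approximate $g$ in $C^k$, for an arbitrary fixed $k$. Below, exponents denoted by $C$ depend only on $k$.

\emph{Splicing.} Call $(S,Y)$ a \emph{geodesic chart} if $g=dS^2+f^2dY^2$ in it. The curves $Y=\mathrm{const}$ are then geodesics. Conversely, a local foliation by geodesics, with a label $Y$ for the leaves, determines such a chart: $S$ is the solution of the eikonal equation whose characteristics are the leaves.

Let $(S,Y)$ and $(S',Y')$ be two close geodesic charts near the box $B=\{|S|,|Y|\le l\}$, with factors $f$ and $f'$. Let $\zeta(S)$ be a cutoff equal to $1$ for $S\le-l/2$ and to $0$ for $S\ge l/2$. Put
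$$
(S'',Y'',f'')=(S,Y,f)+\zeta\cdot(S'-S,Y'-Y,f'-f),\qquad g''=dS''^2+f''^2dY''^2 .
$$
Then $g''=g$ where $|S|\ge l/2$. Let $\zeta_1(Y)$ be supported in $|Y|<l$ and equal to $1$ for $|Y|\le l/2$. The metric $\tilde g=g+\zeta_1\cdot(g''-g)$ equals $g$ outside $B$. For small $c$, the $\tilde g$-geodesic that enters $B$ along $Y'=c$ leaves it along $Y=c$.

Suppose that $1/l$, and the derivatives up to order $k+1$ of the first chart and of its inverse, are at most $\Lambda\ge2$. Then
\begin{equation}\label{splice}
\|\tilde g-g\|_{C^k}\lesssim\Lambda^C\,\|(S'-S,Y'-Y)\|_{C^{k+1}},
\end{equation}
and the construction is valid whenever the right side is small.

\emph{Step 1: a band of closed geodesics.} Let $\gamma_0$ be a prime elliptic closed geodesic of $g$. Let $A_0$ be large in terms of $k$. We use the theorem of Klingenberg and Takens \cite{KT}. Given an open, dense, conjugation-invariant set of finite jets of symplectic maps, it provides an arbitrarily $C^\infty$-small change of the metric which keeps $\gamma_0$ a geodesic and puts the jet of its Poincar\'e map $R$ in that set. We may thus assume that $R$ has no resonance of order at most $A_0+1$, and has nonzero twist.

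As a section we take the unit covectors $(y,p)$ over a short geodesic segment $\Sigma$ orthogonal to $\gamma_0$ at a simple point. In a Birkhoff coordinate $w\in\mathbb C$,
$$
R(w)=R_0(w)+O(|w|^{A_0}),\qquad R_0(w)=e^{2\pi ib(|w|^2)}w,
$$
where $b$ is a polynomial with $0<b(0)<1$ and $b'(0)\ne0$. For every large prime $q$ there are $\rho\asymp q^{-1/2}$ and an integer $0<q'<q$ with $b(\rho^2)=q'/q$.

In the variable $w/\rho$, on the disc of radius two, $R_0$ is a rigid rotation up to $O(\rho^2)$ with all derivatives. So its first $q\asymp\rho^{-2}$ iterates have bounded derivatives. In the same variable, $R-R_0=O(\rho^{A_0-1})$ with all derivatives. The discrete Gronwall lemma gives
\begin{equation}\label{iter}
R^j(\rho e^{i\phi})=\rho e^{i(\phi+2\pi jq'/q)}+O(\rho^{A_0-2})\quad\text{in }C^{k+3}_\phi,\qquad0\le j\le q .
\end{equation}

Let $y(\phi)$ be the $y$-coordinate of $\rho e^{i\phi}$. After a rotation of $w$, the function $y(\phi)/\rho$ converges smoothly to a positive multiple of $\cos\phi$ as $\rho\to0$. For $\phi\in[\pi/3,2\pi/3]$ there is exactly one other angle $\phi^\dagger$ with $y(\phi^\dagger)=y(\phi)$, and it is close to $-\phi$. Moreover,
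$$
|y(\phi')-y(\phi)|\gtrsim\rho\operatorname{dist}(\phi',\{\phi,\phi^\dagger\})\qquad\text{for all }\phi' .
$$
By continuity we can choose $\phi_*$ in this interval with $\phi_*^\dagger-\phi_*\in\frac{2\pi}q(\Z+\frac12)$. Consider the geodesic with initial condition $\rho e^{i\phi_*}$, starting at $x_*\in\Sigma$. By \eqref{iter}, its first $q-1$ returns to $\Sigma$ are at distance $\gtrsim\rho/q\asymp\rho^3$ from $x_*$. So these passages miss a box $B$ of size $\rho^4$ centred at $x_*$.

For $\phi$ near $\phi_*$, consider the geodesics with initial conditions $\rho e^{i\phi}$, and those with initial conditions $R^q(\rho e^{i\phi})$. Since $|y'(\phi_*)|\asymp\rho$, each family foliates a neighbourhood of $B$. Label both by $y(\phi)-y(\phi_*)$. We get geodesic charts $(S,Y)$ and $(S',Y')$, normalized by $S(x_*)=S'(x_*)=0$. Their derivatives up to order $k+1$ are $O(\rho^{-C})$, as are those of their inverses. By \eqref{iter}, the charts differ by $O(\rho^{A_0-C})$ in $C^{k+1}$.

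Now splice. By \eqref{splice}, the metric changes by $O(\rho^{A_0-C})$ in $C^k$. This tends to zero as $q\to\infty$, if $A_0$ was chosen large enough. For small $c$, the geodesic that leaves $B$ along $Y=c$ next enters it along $Y'=c$, and therefore closes up. Let $\gamma$ be the one with $c=0$. It is prime, because it crosses $B$ once. Its Poincar\'e map has a curve of fixed points.

\emph{Step 2: the crossings.} The curve $\gamma$ has finitely many multiple points, at which its branches are pairwise transverse. Near all but finitely many points of $\gamma$, the band is a foliation, since its Jacobi field has isolated zeros. For each passage through a multiple point, choose one such point just before it and one just after it. Take small disjoint boxes around them that meet no other branch.

In the first box, splice the band to a nearby family of geodesics, obtained by a small translation of the initial conditions. Follow this family, with its labels, to the second box, and splice it back there. All the geodesics remain closed. Near the multiple point, the branch has been replaced by an arbitrary nearby geodesic arc. For a dense set of choices of these arcs, the intersections are double points with irrational cosines. No crossing appears elsewhere, because the new curve is $C^1$-close to the old one.

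\emph{Step 3: the shear.} Take one more box away from the crossings, with a geodesic chart of the band. In the coordinates given by $Y$ and its momentum, the linearized Poincar\'e map is a shear. Replace $f$ by a nearby function $\tilde f$ that equals $f$ near the boundary of the box. The curves $Y=\mathrm{const}$ remain geodesics. The shear changes by $\int(\tilde f^{-2}-f^{-2})(S,0)\,dS$, so it can be made nonzero. \qed

\section{Proof of Lemma \ref{hom}}\label{app.hom}

Let $\cA$ be the class of $N$-dependent functions $a(\tau,z)$ on $\T\times\R$ for which every
$$
z^{l_1}\partial_z^{l_2}(N^{-1/2}\partial_\tau)^{l_3}a
$$
is bounded uniformly in $N$. The slack in the $\tau$-derivatives is needed for the crossings. For $Np\in\Z$ put
$$
\mathcal B_p(a)=\iota_*\big(N^{1/4}\vartheta(y)e^{iNp\tau}a(\tau,\sqrt N\,y)\big).
$$
Then $\|\mathcal B_p(a)\|_*\lesssim1$ for every value of $k$. Derivatives that fall on fixed cutoffs give errors $O(N^{-\infty})$, which we ignore.

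Fix $\mathbf i$, and drop it from the notation. Put $\ell=e_{j_1}+e_{j_2}+e_{j_3}-e_{j_4}-e_{j_5}$, $p=\ell\cdot\xi$ and $E=\ell\cdot\xi^2$. Both $p$ and $E$ are rational, and $\Lambda=N^2E+O(N)$.

Expand $F/N$ according to the branch from which each factor is taken. The terms with all factors on one branch give $\mathcal B_p(a)$ with $a\in\cA$. Every other term is localized at a double point $x_0$. Let $(\tau_1,y_1)$ and $(\tau_2,y_2)$ be the coordinates of the two branches there. By transversality, $(y_1,y_2)$ is a chart. So the term has the form
\begin{equation}\label{mixed}
N^{1/4}e^{iN(p_1\tau_1+p_2\tau_2)}\,b(\sqrt N\,y_1,\sqrt N\,y_2),
\end{equation}
where $p_1,p_2$ are rational, $p_1+p_2=p$, and $b$ is bounded in the Schwartz class. If $p_1p_2=0$, this is again of the form $\mathcal B_p(a)$, and we absorb it into the first term. Three cases remain.

\emph{Case 1: a term \eqref{mixed} with $p_1p_2\ne0$.} Let $\phi$ be the crossing angle. The number
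$$
d=|p_1d\tau_1+p_2d\tau_2|^2(x_0)-E=p_1^2+p_2^2+2p_1p_2\cos\phi-E
$$
is irrational, so it is not zero. The operator $-\Delta-\Lambda$ maps \eqref{mixed} to a function of the same form, with amplitude $N^2(d\,b+N^{-1/2}b')$. Here $b'$ is again bounded in the Schwartz class. Divide by $N^2d$ and repeat with the remainder. After finitely many steps the equation is solved to the required accuracy.

\emph{Case 2: the term $\mathcal B_p(a)$ with $p^2\ne E$.} The same iteration applies in the class $\cA$, with $d=p^2-E$.

\emph{Case 3: the term $\mathcal B_p(a)$ with $p^2=E$.} By non-degeneracy, this happens exactly when $\bj=(\mathbf i,j)$ is resonant for some $j$. Then $p=\xi_j$, and $\Lambda=m_j^2+\omega m_j+O(1)$ by \eqref{mismatch}. We use the variable $z=\sqrt{m_j}\,y$, which does not change $\cA$. Taylor's formula gives
$$
e^{-im_j\tau}(-\Delta-\Lambda)e^{im_j\tau}=m_j\big(\cL-\omega+N^{-1/2}\mathcal R\big).
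$$
The operator $\mathcal R$ is a combination of $1$, $\partial_z$, $\partial_z^2$, $\partial_\tau$ and $N^{-1/2}\partial_\tau^2$. Its coefficients and their derivatives grow at most polynomially in $z$, uniformly in $N$. So $\mathcal Rf\in\cA$ whenever $f$ and $\partial_\tau f$ lie in $\cA$.

We claim that for every $a\in\cA$ there are a bounded number $c$ and a function $f$ such that
\begin{equation}\label{solve}
(\cL-\omega)f=a-c\,\phi_0,\qquad f,\ \partial_\tau f\in\cA .
\end{equation}
Conjugate by $U$, which preserves $\cA$, and expand in Hermite functions. By \eqref{osc} we must solve
$$
(2D_\tau+2l\omega)f_l=a_l\quad\text{on }\T .
$$
For $l=0$ we first remove the mean of $a_0$; this defines $c$. For $l\ge1$, the Diophantine condition gives $\|f_l\|_{L^\infty}\lesssim l^C\|a_l\|_{L^\infty}$. The solution operators commute with $\partial_\tau$. Schwartz bounds are equivalent to rapid decay of the Hermite coefficients, so $f\in\cA$. The equation then gives $\partial_\tau f\in\cA$, and \eqref{solve} is proved.

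Since $\phi^{(j)}-\phi_0\in N^{-1/2}\cA$, we obtain
$$
\big(\cL-\omega+N^{-1/2}\mathcal R\big)f=a-c\,\phi^{(j)}+N^{-1/2}a',\qquad a'\in\cA .
$$
We apply \eqref{solve} to $a'$, and continue finitely many times.

Adding the three cases, we find $w$ such that
$$
(-\Delta-\Lambda)w=F-NC_\gamma G^N_\bj\varphi_j+O(N^{-A}),
$$
where $G_\bj^N$ is bounded, and the middle term is present only in Case 3. The function $w$ is bounded in $\|\cdot\|_*$ for every value of $k$. Hence $\|w\|_{*,\infty}\lesssim N$.

It remains to identify $G_\bj^N$. Take the scalar product of the last identity with $\varphi_j$. The left side is $\langle w,(-\Delta-\Lambda)\varphi_j\rangle$, which tends to zero by \eqref{quasi} and \eqref{mismatch}. Then \eqref{overlap} gives $G_\bj^N\to G_\bj$. \qed

\end{document}
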